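\documentclass[12pt,a4paper]{article}
\usepackage{latexsym}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def \Z {\mathbb{Z}}
\def \Q {\mathbb{Q}}
\def \N {\mathbb{N}}
\def \E {\mathbb{E}}
\def \R {{\mathcal{R}}}
\def \Cay {{\rm Cay}}
\def \tr {{\rm tr}}
\def \proof {\noindent{\bf Proof}\quad}
\newcommand{\qed}{\hfill$\Box$\vspace{0.2cm}}

\title{\bf Hamilton cycles in Cayley graphs\\ on groups of bounded exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that for each positive integer $e$, all but finitely many connected Cayley graphs on finite groups of exponent $e$ are Hamiltonian, and indeed contain any prescribed number of edge-disjoint Hamilton cycles. Thus the Lov\'asz conjecture for Cayley graphs has at most finitely many counterexamples of each exponent. The same conclusion holds for generating sets consisting of permutations of bounded support, or of transvections over a fixed finite field. Nothing is assumed about valency or expansion.
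\end{abstract}

\section{Introduction}

The search for Hamilton cycles in Cayley graphs has a long history. For a generating set $S$ of a group $\Gamma$, the {\em Cayley graph} $\Cay(\Gamma,S)$ has vertex set $\Gamma$, and distinct vertices $x$ and $y$ are adjacent when $x^{-1}y$ or $y^{-1}x$ lies in $S$. A conjecture going back to Rapaport Strasser \cite{Rap} and Lov\'asz \cite{Lov} asserts that $\Cay(\Gamma,S)$ is Hamiltonian whenever $\Gamma$ is finite of order at least $3$. A central result on this conjecture is the theorem of Witte \cite{Wit} that it holds for groups of prime power order, that is, for finite groups whose exponent is a prime power. Our aim is to treat every exponent, at the price of finitely many possible exceptions. For $f:\N\to\N$, call a subset $S$ of a group {\em $f$-bounded} if, for every $n$, any $n$ elements of $S$ generate a subgroup of order at most $f(n)$.

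\begin{theorem}\label{mainthm}
For every function $f:\N\to\N$ and every positive integer $k$ there is an integer $n_0$ with the following property. If $\Gamma$ is a finite group of order at least $n_0$ and $S$ is an $f$-bounded generating set of $\Gamma$, then $\Cay(\Gamma,S)$ has $k$ pairwise edge-disjoint Hamilton cycles.
\end{theorem}

\begin{corollary}\label{maincor}
Fix positive integers $k$, $e$ and $c$, and a finite field $\mathbb F$. In each of the following cases, $\Cay(\Gamma,S)$ has $k$ pairwise edge-disjoint Hamilton cycles provided the finite group $\Gamma=\langle S\rangle$ is sufficiently large.
\begin{itemize}
\item[$(1)$] The exponent of $\Gamma$ divides $e$.
\item[$(2)$] $S$ is a set of permutations, each of which moves at most $c$ points.
\item[$(3)$] $S$ is a set of invertible matrices $g$ over $\mathbb F$ for which $g-1$ has rank at most $c$.
\end{itemize}
\end{corollary}

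Theorem \ref{mainthm} is obtained by combining Lemmas \ref{lifting}, \ref{limit} and \ref{linked}, and for Corollary \ref{maincor} we need only name $f$. In case $(1)$ it is provided by Zelmanov's solution of the restricted Burnside problem \cite{HalHig,Zel1,Zel2}, which says that a finite group with $n$ generators and exponent dividing $e$ has order bounded in terms of $n$ and $e$. In case $(2)$ we take $f(n)=(cn)!$. In case $(3)$ we take $f(n)=|\mathbb F|^{c^2n^2}$, because for every $h$ in the group generated by $n$ given elements of $S$, the map $h-1$ vanishes on a fixed subspace of codimension at most $cn$ and has its image in a fixed subspace of dimension at most $cn$. The proof gives no explicit value of $n_0$, and it does not decide the finitely many cases that remain for a given $f$.

Besides groups of prime power order, the conjecture is known for abelian groups (see \cite{CheQui}), for groups whose commutator subgroup is cyclic of prime power order \cite{KeaWit}, and for various orders with few prime factors, such as $pqrs$ \cite{LehMagMir}. It is also known for sets of transpositions \cite{KomLis} and for the standard generators of finite reflection groups \cite{ConSloWil}; the survey \cite{PakRad} has further examples. As far as we know, Corollary \ref{maincor}$(1)$ is new, even when $k=1$, for every $e$ having at least two distinct prime factors.

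Other work imposes conditions on the graph rather than on the group. The conjecture holds for large Cayley graphs of order $n$ with valency linear in $n$ \cite{ChrHlaMat}, and more generally with valency at least $n^{1-\alpha}$ for a certain $\alpha>0$ \cite{BedDraMuyPav}. Hamilton cycles have also been found in strong spectral expanders \cite{DraMonMunPokSud}, and in much weaker regular expanders whose valency is at least a large power of $\log n$ \cite{BraJan}. These theorems do not apply to minimal generating sets, to which the conjecture reduces. Such a set has at most $\log_2n$ elements, and deleting any one of them disconnects the graph.

Our construction resembles the one that Bryant, Herke, Maenhaut and Smith \cite{BryHerMaeSmi} used to decompose line graphs into Hamilton cycles, from which we take the term Hamilton fragment and the idea of a connector. They place a copy of a single {\em Hamilton fragment} on each clique of a line graph, control the resulting cycles by making parts of the fragment amalgamate to a cycle, and merge the cycles with local {\em connectors} that work however the rest of the $2$-factor is arranged. Here the fragments are placed on the cosets of a subgroup $K$. A fragment is a cycle through all of $K$ in which a small proportion of the steps need not be edges, and from which many vertices can be removed without breaking the cycle. The missing steps, and then the connectors, are built from vertices borrowed from other cosets. This shows that a larger subgroup $H$, still of bounded order, has spanning systems of paths with prescribed ends, and the cosets of $H$ are then joined together.

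Several further ideas are taken from elsewhere. Borrowing vertices is a form of the absorbing method \cite{RodRucSze}, and our absorbers are of the kind used in random graphs \cite{KuhOst,Mon}. Absorption and the Local Lemma were combined in the hypercube in \cite{ConEspGirKuhOst}, and Hamilton cycles in other products with many factors are studied in \cite{Cart}. Merging cycles along a spanning tree is a familiar device; see for example \cite{MutNumWal}.

Section \ref{Section2} reduces the problem to finding a suitable subgroup. In Section \ref{Section3} we use Ramsey's theorem to pass to a highly symmetric set of generators, and construct short paths and absorbers there. The fragments are built in Section \ref{Section4} and assembled in Section \ref{Section5}.

\section{From subgroups to Hamilton cycles}\label{Section2}

All cosets are left cosets. A subset $S$ of a group is {\em irredundant} if no element of $S$ lies in the subgroup generated by the others. In that case, for $J\subseteq S$, each coset of $\langle J\rangle$ induces a copy of $\Cay(\langle J\rangle,J)$ in $\Cay(\langle S\rangle,S)$.

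A {\em virtual edge} is a walk of odd length, thought of as joining its two ends. A {\em virtual cycle} consists of pairwise vertex-disjoint paths $P_i$ ($i\in\Z_n$, $n\geq1$), which may be single vertices, together with a virtual edge from the last vertex of $P_i$ to the first vertex of $P_{i+1}$ for each $i$. Its vertices are those of the paths, and no restriction is placed on the interior vertices of the walks.

\begin{lemma}\label{exchange}
Suppose two vertex-disjoint virtual cycles have virtual edges joining $a$ to $b$ and $a'$ to $b'$ respectively, and $W$ is a walk of length $\delta$ from $a$ to $a'$. Then these virtual edges can be replaced by two others, made up of the old ones and two copies of $W$, so that the two virtual cycles become one. The total length of the virtual edges increases by $2\delta$.
\end{lemma}

\proof
If $\delta$ is odd, join $a$ to $a'$ and $b$ to $b'$. If $\delta$ is even, join $a$ to $b'$ and $b$ to $a'$.
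\qed

The next lemma will be used to choose spanning trees whose edges do not interfere with each other. It is essentially a case of a theorem of Aharoni and Berger \cite{AhaBer}, and we prove it by the method of Haxell \cite{Hax}.

\begin{lemma}\label{conflictfree}
Let a reflexive and symmetric relation, called conflict, be given on the elements of a finite matroid. Suppose there is a random base such that, for each element $x$, the expected number of elements of the base that conflict with $x$ is at most $1/2$. Then there is a base in which no two distinct elements conflict.
\end{lemma}

\proof
Suppose not. A {\em state} consists of a conflict-free independent set $F$ of maximum size, and elements $x_1,\ldots,x_n$ with $n\geq0$, such that
\begin{itemize}
\item[(a)] $x_i$ is not in the span of $F\setminus Y_{<i}$; and
\item[(b)] $x_i$ conflicts with no element of $\{x_1,\ldots,x_{i-1}\}\cup Y_{<i}$.
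\end{itemize}
Here $Y_i$ is the set of elements of $F$ that conflict with $x_i$, and $Y_{<i}=Y_1\cup\cdots\cup Y_{i-1}$. The $x_i$ are distinct and lie outside $F$, and the $Y_i$ are pairwise disjoint. Choose a state for which $(|Y_1|,\ldots,|Y_n|,\infty)$ is lexicographically least.

Suppose every $Y_i$ is non-empty, and let $Y$ be their union, so that $n\leq|Y|$. As $F$ is not a base, every base has at least $|Y|+1$ elements outside the span of $F\setminus Y$. On average, at most $|Y|$ elements of the random base conflict with an element of $\{x_1,\ldots,x_n\}\cup Y$. So the state can be extended by an element $x_{n+1}$, contrary to its choice.

Hence $Y_i=\emptyset$ for some $i$. By the maximality of $F$ there is a circuit in $F\cup\{x_i\}$, and by (a) it meets $Y_{<i}$. Let $h$ be least such that the circuit contains some $y\in Y_h$, and let $F'=(F\setminus\{y\})\cup\{x_i\}$. Then $F'$ is independent and conflict-free, and $F'\setminus Y_{<l}$ and $F\setminus Y_{<l}$ have the same span for all $l\leq h$. Thus $F'$ and $x_1,\ldots,x_h$ form a state in which $Y_1,\ldots,Y_{h-1}$ are unchanged and $Y_h$ has lost $y$. This is again a contradiction.
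\qed

We call a connected graph $X$ {\em fully $r$-linked} if it has the following property. Let $R$ be any set of at most $r$ vertices, and let $a_1,b_1,\ldots,a_n,b_n$ ($n\geq1$) be distinct elements of $R$ such that each $a_i$ is joined to $b_i$ by a walk of odd length. Then there are vertex-disjoint paths, one from $a_i$ to $b_i$ for each $i$, which cover $V(X)$ and contain no edge with both ends in $R$.

\begin{lemma}\label{lifting}
Let $S$ be an irredundant generating set of a finite group $\Gamma$, any two elements of which generate a subgroup of order at most $\ell$. Let $k\geq2$ and $r=4k^2\ell^3$. Suppose $J_1,\ldots,J_k$ are pairwise disjoint subsets of $S$ such that
\begin{itemize}
\item[$(1)$] the subgroups $H_i=\langle J_i\rangle$ all have the same order $h\geq r$; and
\item[$(2)$] each $\Cay(H_i,J_i)$ is fully $r$-linked.
\end{itemize}
Then $\Cay(\Gamma,S)$ has $k$ pairwise edge-disjoint Hamilton cycles.
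\end{lemma}

\proof
For each $i$ fix an element $s$ of $J_i$, and let $g\in S\setminus J_i$. If $g\notin\langle gs\rangle$, then $1,g,gs,gsg,\ldots$ is a cycle. Otherwise $g$ and $s$ commute, and $1,g,gs,s$ is a cycle. In either case the cycle lies in $\langle g,s\rangle$, and its edges are alternately {\em outer} edges, labelled $g^{\pm1}$, and edges labelled $s^{\pm1}$. Let $C(i,x,g)$ be its left translate by $x\in\Gamma$.

Regard $(i,x,g)$ as an edge joining $xH_i$ to $xgH_i$. For each $i$ this gives a connected multigraph on the cosets of $H_i$, and we take the direct sum of the $k$ graphic matroids. Partition each coset of each $H_i$ into $4k^2\ell^2$ {\em cells} of size at most $h/(2k^2\ell^2)$, and let two triples conflict if their cycles meet a common cell. Translate a fixed base by a uniformly random element of $\Gamma$. A base has fewer than $k|\Gamma|/h$ elements, so the expected number of its cycles through any one vertex is less than $k\ell/h$. A given cycle meets at most $k\ell$ cells, and these contain at most $h/(2k\ell)$ vertices in all. Lemma \ref{conflictfree} therefore gives a conflict-free base. Its cycles are pairwise vertex-disjoint, and each coset of each $H_i$ contains at most $r$ of their vertices.

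Fix $i$, and view the chosen cycles $C(i,x,g)$ as virtual cycles whose paths are the outer edges. Every coset of $H_i$ contains at least one virtual edge. While some coset contains virtual edges of two different virtual cycles, merge these by Lemma \ref{exchange}, using a walk inside the coset. The outer edges connect all the cosets of $H_i$, so we finish with a single virtual cycle. Now apply $(2)$ in each coset of $H_i$, taking $R$ to be the set of its vertices that lie on any of the chosen cycles, to replace the virtual edges by paths covering the coset. The result is a Hamilton cycle.

The outer edges of different Hamilton cycles are vertex-disjoint. The remaining edges of the $i$th Hamilton cycle are labelled by elements of $J_i^{\pm1}$, and by the choice of $R$ none of them is an outer edge of another Hamilton cycle. So the $k$ Hamilton cycles are pairwise edge-disjoint.
\qed

\section{Homogeneous groups}\label{Section3}

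Let $G$ be a group generated by elements $s_x$ ($x\in\Q$), and for $I\subseteq\Q$ write $G(I)=\langle s_x:x\in I\rangle$. We call $G$ {\em homogeneous} if
\begin{itemize}
\item $G(I)$ is finite for every finite $I$;
\item $s_x\notin G(\Q\setminus\{x\})$ for every $x$; and
\item for each order-preserving bijection $\phi:I\to I'$ between finite subsets of $\Q$, the map $s_x\mapsto s_{\phi(x)}$ extends to an isomorphism $G(I)\to G(I')$, also written $\phi$.
\end{itemize}
We put $G_n=G(\{1,\ldots,n\})$ and $X_n=\Cay(G_n,\{s_1,\ldots,s_n\})$. Note that $|G_n|\geq2^n$. The following lemma is the usual construction of indiscernibles \cite{EhrMos}.

\begin{lemma}\label{limit}
Let $\mathcal S$ be a family of $f$-bounded irredundant subsets of finite groups, whose sizes are unbounded. Then there is a homogeneous group $G$ such that, for every $n$, some member of $\mathcal S$ contains elements $g_1,\ldots,g_n$ for which $s_i\mapsto g_i$ defines an isomorphism $G_n\to\langle g_1,\ldots,g_n\rangle$.
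\end{lemma}

\proof
The {\em type} of an $n$-tuple of distinct elements of a member of $\mathcal S$ is the set of relations it satisfies. This is a subgroup of index at most $f(n)$ in the free group of rank $n$, so there are finitely many types for each $n$. Call a tuple {\em uniform} if any two of its subsequences of equal length have the same type. By Ramsey's theorem there are uniform tuples of every length. Subsequences of uniform tuples are uniform, so K\H onig's lemma gives types $\tau_1,\tau_2,\ldots$ such that each $\tau_n$ is the type of an $n$-tuple whose subsequences of length $l$ have type $\tau_l$, for all $l\leq n$. Attach to each $n$-subset of $\Q$, listed in increasing order, the group with relations $\tau_n$. Inclusions of subsets induce injective homomorphisms, and we let $G$ be the direct limit.
\qed

Until the final proof of the paper, $G$ is a fixed homogeneous group and $X$ is its Cayley graph with respect to $\{s_x:x\in\Q\}$. If $X$ is bipartite we put $\sigma=s_1$, and otherwise we put $\sigma=1$. Two vertices form an {\em admissible} pair if they are joined by a walk of odd length. So every pair is admissible when $X$ is not bipartite.

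The {\em unit with entry $x$} is the path with vertex set $\{x,x\sigma\}$. It is an edge if $X$ is bipartite and a single vertex otherwise. A {\em route from $a$ to $b$} is a sequence of pairwise disjoint units, with entries $x_1,\ldots,x_n$ ($n\geq1$), such that $a$ is adjacent to $x_1$, $x_i\sigma$ is adjacent to $x_{i+1}$ for $i<n$, and $x_n\sigma$ is adjacent to $b$. The vertices of the route are those of its units. An {\em absorber} for a unit $U$ is a pair of paths with the same ends, called {\em long} and {\em short}, such that the vertex set of the long path is the disjoint union of $V(U)$ and the vertex set of the short path.

To find routes we use the following weak form of Hamidoune's results on the connectivity of vertex-transitive digraphs \cite{Ham}.

\begin{lemma}\label{digraph}
Let $D$ be a finite strongly connected vertex-transitive digraph, without loops or parallel arcs, of outdegree at least $2$. Then $D-v$ is strongly connected for every vertex $v$.
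\end{lemma}

\proof
Otherwise $V(D)$ has a partition into non-empty sets $\{v\}$, $A$ and $B$ with no arc from $A$ to $B$. Choose one with $\min(|A|,|B|)$ least. Indegrees and outdegrees are equal, so after reversing all arcs if necessary we may assume $|A|\leq|B|$. Let $c\geq1$ be the number of arcs leaving $A$. They all end at $v$, so $|A|\geq2$. Also, exactly $c$ arcs enter $A$.

Let $a\in A$, and let $\{a\}$, $A'$, $B'$ be the image of the partition under an automorphism taking $v$ to $a$. If $v\in A'$, then no arc leaves $A\cup A'$, so $B\subseteq A'\setminus\{v\}$ and $|B|<|A|$. Hence $v\in B'$. Every arc leaving $A\cap A'$ then ends at $a$, so $A\cap A'=\emptyset$ by minimality. Thus the $c$ arcs from $A'$ to $a$ all enter $A$. As this holds for each $a\in A$, at least $2c$ arcs enter $A$, a contradiction.
\qed

\begin{lemma}\label{oneroute}
Let $1\in I\subseteq\Q$, let $x$ and $x'$ be distinct elements of $\Q\setminus I$, and let $a,b\in G(I)$ be an admissible pair. Then there is a route from $a$ to $b$ whose vertices all lie in $G(I\cup\{x,x'\})\setminus G(I)$.
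\end{lemma}

\proof
We may assume $a=1$. Let $E$ be the subgroup of elements represented by words of even length, so $E=G$ if $X$ is not bipartite. A {\em step} is right multiplication by $t\sigma$, where $t=s_i^{\pm1}$ for some index $i$. If $1\in I'\subseteq\Q$, then the elements $t\sigma$ with index in $I'$ generate $E\cap G(I')$. This is clear if $\sigma=1$, and otherwise follows from $(t\sigma)(t'\sigma)^{-1}=tt'^{-1}$. All elements of $G$ have finite order, so they generate this group as a semigroup too. In particular, with $M=E\cap G(I)$, we can move between any two elements of a coset of $M$ by steps with index in $I$, without leaving the coset.

Choose a finite $I_0\subseteq I$ with $1\in I_0$ and $b\in G(I_0)$, and put $F=E\cap G(I_0\cup\{x,x'\})$. Let $D$ be the digraph on $\{yM:y\in F\}$ with an arc from $yM$ to $yt\sigma M$ whenever $y\in F$, the index of $t$ is in $I_0\cup\{x,x'\}$, and the two cosets differ. Then $D$ is finite and strongly connected, and $F$ acts transitively on it. The cosets $M$, $s_x\sigma M$ and $s_{x'}\sigma M$ are distinct, so $D-M$ is strongly connected by Lemma \ref{digraph}.

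Both $s_x\sigma$ and $bs_x$ lie in $F\setminus M$. Following a path in $D-M$, and moving within cosets as necessary, we get from $s_x\sigma$ to $bs_x$ by steps without visiting $M$. Removing repetitions leaves distinct elements $s_x\sigma=y_1,\ldots,y_n=bs_x$ of $E\setminus M$, each obtained from the previous one by a step. The units with entries $y_i\sigma^{-1}$ avoid $G(I)$. They are pairwise disjoint, because in the bipartite case their entries lie outside $E$. So they form the required route.
\qed

A {\em gap} of a finite set $\Lambda\subseteq\Q$ is a maximal interval of $\Q$ disjoint from $\Lambda$. The next lemma lets us turn one route into many disjoint routes of the same length.

\begin{lemma}\label{copying}
Let $\Delta$ be a gap of a finite set $\Lambda$, let $\Delta'\subseteq\Delta$ be infinite, let $A\subseteq\Delta$ be finite, and let $v\in G(\Lambda\cup A)\setminus G(\Lambda\cup\Delta')$. If $\phi:\Lambda\cup A\to\Q$ is an order-preserving injection, and $I$ is a closed interval with rational ends that contains $\phi(A)$ and is disjoint from $\phi(\Lambda)$, then $\phi(v)\notin G(\Q\setminus I)$.
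\end{lemma}

\proof
For $A'\subseteq\Delta$ with $|A'|=|A|$, let $v[A']$ be the image of $v$ under the order-preserving map that fixes $\Lambda$ and takes $A$ to $A'$. Suppose $\phi(v)\in G(Y)$, where $Y$ is finite, contains $\phi(\Lambda)$ and is disjoint from $I$. There is an order-preserving map that fixes $Y$ and moves $\phi(A)$ to the right of $I$, and this map fixes $\phi(v)$. By homogeneity it follows that $v[A']=v[A'']$ whenever $A''$ lies entirely to the right of $A'$ in $\Delta$. Take $A'\subseteq\Delta'$, and take $A''$ to the right of both $A$ and $A'$. Then $v=v[A'']=v[A']\in G(\Lambda\cup\Delta')$, a contradiction.
\qed

A {\em short word} is a word of length at most $5$ in the $s_i^{\pm1}$ ($i=1,2,\ldots$), which is required to have odd length if $X$ is bipartite. Given an integer $C$, a {\em block} is a set $B$ of $C$ consecutive integers greater than $1$, and $B$ is {\em free} for a word if it contains no index occurring in the word. We say that an element of $G$ {\em depends on} $B$ if it does not lie in $G(\Q\setminus[\min B,\max B])$.

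\begin{lemma}\label{gadgets}
There is an integer $C\geq2$ with the following properties.
\begin{itemize}
\item[$(1)$] For each short word $w$ and each block $B$ that is free for $w$, there is a route $\R(w,B)$ from $1$ to $w$ with at most $C$ units. Its vertices all depend on $B$, and lie in the subgroup generated by $s_1$, the letters of $w$ and the $s_i$ with $i\in B$.
\item[$(2)$] For each block $B$, the unit with entry $1$ has an absorber in $G(\{1\}\cup B)$ with at most $C$ vertices, in which every vertex outside the unit depends on $B$.
\end{itemize}
\end{lemma}

\proof
For $(1)$, let $\Lambda$ consist of $1$ and the indices in $w$, and let $\Delta$ be a gap of $\Lambda$. Up to order-preserving maps there are finitely many possibilities for $(w,\Delta)$. For one representative of each, choose $\Delta'\subseteq\Delta$ such that $\Delta'$ and $\Delta\setminus\Delta'$ are infinite, and apply Lemma \ref{oneroute} with $I=\Lambda\cup\Delta'$ and $x,x'\in\Delta$. The route obtained lies in $G(\Lambda\cup A)$ for some finite $A\subseteq\Delta$. If $C$ is large enough, then for any $w$ and $B$ we obtain $\R(w,B)$ from the appropriate representative by an order-preserving map that fixes $1$ and takes $A$ into $B$. Its vertices depend on $B$ by Lemma \ref{copying}.

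For $(2)$, let $U$ be the unit with entry $1$, and let $G'=G(\Q\cap[1,2))$. By the same argument, it is enough to construct one absorber for $U$ that uses only indices at least $1$ and meets $G'$ only in $U$. Suppose finitely many vertices have been used so far. Then any two of them can be joined by a path whose interior avoids $G'$ and all used vertices. For an admissible pair this is Lemma \ref{oneroute}, with $I$ containing $\Q\cap[1,2)$ and all indices used so far. For any other pair we first move from one of the two vertices along a generator with a new index.

We next find a cycle consisting of $U$ followed by an even number of vertices $v_1,\ldots,v_{2n}$ outside $G'$. If $X$ is bipartite, join the two ends of $U$ by a path as above. If not, then $G'$ contains an odd cycle by homogeneity. Translate this cycle by $s_2$, join $1$ to two of its vertices by successive paths as above, and complete an odd cycle through $1$ using one of the two arcs between these vertices.

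Finally, join $v_i$ to $v_{2n-i}$ by successive paths $Q_i$ as above, for $1\leq i<n$. The two paths
$$v_{2n},\ U,\ v_1Q_1v_{2n-1},\ v_{2n-2}Q_2v_2,\ v_3Q_3v_{2n-3},\ \ldots,\ v_n$$
and
$$v_{2n},\ v_{2n-1}Q_1v_1,\ v_2Q_2v_{2n-2},\ v_{2n-3}Q_3v_3,\ \ldots,\ v_n$$
form an absorber for $U$.
\qed

We fix $C$ and the routes $\R(w,B)$ from now on. Observe that the absorbers given by $(2)$ for disjoint blocks meet only in their common unit. Similarly, if $B$ and $B'$ are disjoint free blocks whose elements all exceed $j$, then no coset of $G_j$ meets both $\R(w,B)$ and $\R(w,B')$.

\section{Hamilton fragments}\label{Section4}

Fix $j_0$ such that $\{2,\ldots,j_0\}$ contains more than $C^2$ pairwise disjoint blocks, and let $K_0=G_{j_0}$. A {\em pattern} on a coset of $K_0$ is a partition of the coset into directed paths, called {\em pieces}, together with the following data.
\begin{itemize}
\item One piece, which is a single edge, is designated as the {\em port}.
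\item Some of the other pieces are designated as long paths of absorbers. For each of these the unit and the short path are specified, and the unit is given one of the colours $1$, $2$ and $3$.
\end{itemize}
The units specified in this way are said to be {\em present}. They are pairwise disjoint, and none contains an end of a piece. To {\em borrow} a present unit is to replace the long path of its absorber by the short path. This frees the unit and has no other effect on the vertex set of a path or cycle containing the long path.

\begin{lemma}\label{patterns}
There is a constant $\rho>0$ with the following property. If patterns are chosen independently and uniformly at random on the cosets of $K_0$, then for any colour and any set of at most $C$ pairwise disjoint units, the probability that all these units are present with that colour is at least $\rho$.
\end{lemma}

\proof
Each unit lies in one coset of $K_0$, and a coset has finitely many patterns. So it is enough to show that any $C$ or fewer disjoint units in one coset are present in some pattern. Each unit has more than $C^2$ absorbers in the coset, with at most $C$ vertices each, that meet only in the unit. We can therefore choose disjoint absorbers greedily. They cover at most $C^2$ vertices and $X_{j_0}$ has valency greater than $C^2$, so an edge is left for the port. Each remaining vertex forms a piece on its own.
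\qed

Let $j>j_0$ and $K=G_j$. A {\em Hamilton fragment} on $K$ consists of a pattern on each coset of $K_0$ in $K$, and a virtual cycle in $X_j$ whose paths are precisely the pieces of these patterns, each traversed in either direction. Its virtual edges of length greater than $1$ are called {\em requests}, and its {\em cost} is the total length of the requests. Hamilton fragments on other cosets of $K$ are defined by translation.

The point of the next lemma is that the cost per vertex can be made arbitrarily small while $\rho$ stays fixed.

\begin{lemma}\label{fragment}
Let $\varepsilon>0$. For all sufficiently large $j$ there is a random Hamilton fragment on $K=G_j$ such that
\begin{itemize}
\item[$(1)$] its patterns are independent and uniformly distributed;
\item[$(2)$] its distribution is invariant under left multiplication by $K$; and
\item[$(3)$] its cost is always at most $2|K|^2$, and has expectation at most $\varepsilon|K|$.
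\end{itemize}
\end{lemma}

\proof
Fix an integer $L\geq\max(2,8|K_0|/\varepsilon)$. Implied constants in this proof may depend on $K_0$ and $L$, but not on $j$. Let $N=|K|$, let $d$ be the valency of $X_j$, and let $T=\{s_i^{\pm1}:j_0<i\leq j\}$. Then $j\leq d\leq2j$ and $|T|=d-O(1)$. Give each coset of $K_0$ in $K$ a uniformly random pattern and a uniformly random {\em level} in $\Z_L$, all independently. By symmetry there is a number $p\geq1/|K_0|$ such that each vertex is the first vertex of its piece with probability $p$, and the last with probability $p$.

Let $D$ be the bipartite graph with vertices $x^+$ and $x^-$ ($x\in K$), and with an edge $x^+y^-$ whenever $x$ and $y$ are adjacent. It has $Nd$ edges. Call $x^+y^-$ {\em good} if $x^{-1}y\in T$, $x$ is the last vertex of a piece, $y$ is the first vertex of a piece, and the level of $yK_0$ is one more than that of $xK_0$. Define a vector $\omega$ on $E(D)$ by giving $x^+y^-$ the value $1$ if $y$ immediately follows $x$ on a piece, the value $L/(p|T|)$ if $x^+y^-$ is good, and the value $0$ otherwise. Let $\partial$ be the vertex-edge incidence matrix of $D$, and put $\beta=\partial\omega-\mathbf 1$. We first show that there is a vector $\eta$ on $E(D)$ with
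\begin{equation}\label{transport}
\partial\eta=\beta\qquad\mbox{and}\qquad\E\|\eta\|_1=O(N/\sqrt d).
\end{equation}

If $x$ is not the last vertex of its piece, then $\beta(x^+)=0$. If it is, condition on the pattern and level of $xK_0$. The cosets $xtK_0$ ($t\in T$) differ from $xK_0$, and two of them can coincide only if the two elements of $T$ have the same index. So $(\partial\omega)(x^+)$ is a sum of $O(d)$ independent terms of size $O(1/d)$, and it has mean $1$. The same applies to $x^-$. Hence $\E\beta=0$ and $\E\|\beta\|_1=O(N/\sqrt d)$.

It follows that $\beta=\partial\xi$, where $\xi=\omega-\E\omega$. The coordinate of $\xi$ at $x^+y^-$ is determined by the choices on $xK_0$ and $yK_0$. It has size $O(1/d)$ if $x^{-1}y\in T$, and at most $1$ otherwise. A coset of $K_0$ is involved in $O(d)$ edges of the first kind and $O(1)$ of the second. So the rows of the covariance matrix of $\xi$ have bounded absolute sums, and this matrix has operator norm $O(1)$.

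Let $P$ be $-1/d$ times the adjacency matrix of $D$, let $Q=\partial\partial^{\sf T}=d(1-P)$, and let $Q^\dagger$ be the pseudoinverse of $Q$, which commutes with $P$. Put
$$\Theta=\partial^{\sf T}Q^\dagger P^2\partial\qquad\mbox{and}\qquad\eta=\tfrac1d\,\partial^{\sf T}(\beta+P\beta)+\Theta\xi.$$
Since $QQ^\dagger\partial=\partial$, we have $\partial\eta=(1-P^2)\beta+P^2\beta=\beta$. The first term of $\eta$ has $1$-norm at most $2\|\beta\|_1$. For the second term,
$$\E\|\Theta\xi\|_2^2\leq O(1)\,\tr(\Theta^{\sf T}\Theta)=O(1)\,\tr(P^4Q^\dagger Q)\leq O(1)\,\tr(P^4).$$
By irredundance, no index occurs exactly once in a relation between the generators. So there are $O(d^2)$ closed walks of length $4$ at each vertex, and $\tr(P^4)=O(N/d^2)$. The Cauchy--Schwarz inequality now gives $\E\|\Theta\xi\|_1=O(\sqrt{Nd}\sqrt{N/d^2})$, and (\ref{transport}) is proved.

Consider the uncapacitated network on $V(D)$ in which each good edge can be traversed from $x^+$ to $y^-$ at price $0$, and each edge of $D$ can be traversed in either direction at price $1$. Place a supply of $1$ at $x^+$ for each last vertex $x$ of a piece, and a demand of $1$ at $y^-$ for each first vertex $y$. The restriction of $\omega$ to the good edges, together with $-\eta$, is a feasible flow of total price $\|\eta\|_1$, where positive values are directed from $x^+$ to $y^-$. By the integrality theorem for network flows, the supplies can be matched to the demands by paths of total price at most $\|\eta\|_1$. A path of price $0$ is a single good edge. A path of price $c\geq1$ has length at most $2c+1\leq3c$, because two consecutive steps cannot both have price $0$.

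These paths project to walks of odd length in $X_j$, and so they arrange the pieces into virtual cycles whose requests have total length at most $3\|\eta\|_1$. A virtual cycle that uses only paths of price $0$ passes through all $L$ levels. So there are at most $N/L+\|\eta\|_1$ virtual cycles.

While there is more than one virtual cycle, some edge of $X_j$ joins pieces of different virtual cycles, and ends of these two pieces are at distance less than $2|K_0|$. Lemma \ref{exchange} merges the two virtual cycles and adds at most $4|K_0|$ to the total length of the requests. We arrive at a Hamilton fragment whose expected cost is at most $4|K_0|N/L+O(N/\sqrt d)$, which is at most $\varepsilon N$ for large $j$. Replacing each virtual edge by a shortest one with the same ends makes each length at most $2N$, and gives $(3)$. Finally, translating the fragment by an independent uniformly random element of $K$ gives $(2)$ and preserves $(1)$.
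\qed

\section{From Hamilton fragments to fully linked graphs}\label{Section5}

We use the Chernoff bounds for sums of independent bounded random variables, and the following form of the Local Lemma; see \cite{AloSpe}. Suppose finitely many events are each determined by some of a family of independent random variables. Suppose also that for each event $A$, the probabilities of the events sharing a variable with $A$, including $A$ itself, have sum at most $1/8$. Then with positive probability none of the events occurs.

The constants $C$, $K_0$ and $\rho$ have been fixed. Put
$$\gamma=\frac{\rho^3}{6400\,C}\qquad\mbox{and}\qquad\varepsilon=\frac{\gamma}{4(C+1)}.$$
Choose $j$ sufficiently large in terms of these constants, and let $K=G_j$. Let $r$ be a given positive integer, let $q$ be sufficiently large in terms of $K$ and $r$, and put $m=j+Cq$ and $H=G_m$. Divide $\{j+1,\ldots,m\}$ into $q$ blocks. These are the only blocks used in this section, and all walks are in $X_m$.

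For a virtual edge $W=(p_0,p_1,\ldots,p_{2n+1})$, the {\em unrestricted experiment} is as follows.
\begin{itemize}
\item For $0\leq i\leq n$, choose $u_i\in\{s_{j+1},\ldots,s_m\}$ independently and uniformly. The $i$th {\em station} is the unit with entry $x_i=p_{2i}u_i$. Also put $x_{n+1}=p_{2n+1}$.
\item The element $(x_i\sigma)^{-1}x_{i+1}$ is given by a short word $w_i$, which has the form $\sigma^{-1}u_i^{-1}tt'u_{i+1}$ for $i<n$ and $\sigma^{-1}u_n^{-1}t$ for $i=n$, where $t$ and $t'$ are labels of edges of $W$. For $0\leq i\leq n$, independently choose a uniformly random block $B_i$ that is free for $w_i$. The $i$th {\em leg} is the route $x_i\sigma\R(w_i,B_i)$.
\end{itemize}
Stations and legs are called {\em parts}. If the parts are pairwise disjoint, then taken in order they form a route from $p_0$ to $p_{2n+1}$. The $i$th station and leg lie within distance $2C+2$ of $p_{2i}$. Since different blocks give disjoint legs, any one part contains a given vertex with probability at most $2/q$. Let $\nu_W(v)$ be the expected number of parts that contain $v$. Writing $|W|$ for the length of $W$, we have
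\begin{equation}\label{nu}
\sum_{v\in H}\nu_W(v)\leq2(C+1)|W|\qquad\mbox{and}\qquad\nu_{xW}(xv)=\nu_W(v)\quad(x\in H).
\end{equation}
A family of virtual edges is {\em light} if $\sum_W\nu_W(v)\leq\gamma$ for every $v\in H$.

\begin{lemma}\label{placement}
One can place a Hamilton fragment on each coset of $K$ in $H$ so that
\begin{itemize}
\item[$(1)$] for each colour and each $p\in H$, there are at least $\rho(m-j)/2$ elements $u$ of $\{s_{j+1},\ldots,s_m\}$ for which the unit with entry $pu$ is present with that colour;
\item[$(2)$] for each colour, each $a\in H$ and each short word $w$ in $s_1^{\pm1},\ldots,s_m^{\pm1}$, there are at least $\rho q/2$ free blocks $B$ for which all units of $a\R(w,B)$ are present with that colour; and
\item[$(3)$] the family of all requests is light.
\end{itemize}
\end{lemma}

\proof
Place independent copies of the random fragment of Lemma \ref{fragment} on the cosets. Different elements $u$ in $(1)$, and different blocks in $(2)$, involve disjoint sets of cosets of $K$. At least $q-5$ blocks are free for $w$. So by Lemma \ref{patterns} and the Chernoff bound, each instance of $(1)$ or $(2)$ fails with probability $\exp(-\Omega(q))$.

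Let $\lambda(v)$ be the sum of $\nu_W(v)$ over all requests $W$. The distribution of the whole placement is invariant under left multiplication by $H$, so $\E\lambda(v)$ does not depend on $v$. By (\ref{nu}) it is at most $2(C+1)\varepsilon=\gamma/2$. Moreover $\lambda(v)$ is a sum of independent contributions, one from each coset, and each is $O(|K|^2/q)$. Thus $\lambda(v)>\gamma$ with probability $\exp(-\Omega(q))$, where the implied constant may depend on $K$.

There are $O(m^5)$ conditions at each vertex, and each involves only the cosets within distance $2C+2$ of that vertex. With $K$ fixed, each condition therefore shares a coset with at most $q^{O(1)}$ others. The Local Lemma applies when $q$ is large.
\qed

Fix such a placement. Suppose a colour is given, and at most $r$ present units are declared {\em forbidden}. The {\em restricted experiment} is defined like the unrestricted one, except that each $u_i$, and then each $B_i$, is chosen uniformly from those choices whose units are all present, have the given colour and are not forbidden. For a family of virtual edges we run the experiments independently. By Lemma \ref{placement} there are always at least $\rho(m-j)/4$ choices for $u_i$ and at least $\rho q/4$ choices for $B_i$. This has two consequences.
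\begin{itemize}
\item[(R1)] The probability that a given part contains a given vertex is at most $(4/\rho)^3$ times the corresponding probability in the unrestricted experiment.
\item[(R2)] Any two distinct parts share a unit with probability $O(1/q)$.
\end{itemize}
For (R1), note that a part is determined by at most three choices. For (R2), two stations are independent. If one of the parts is a leg, we condition on all choices except that of its block, and use the fact that different blocks give disjoint legs.

\begin{lemma}\label{routing}
Given a colour, at most $r$ forbidden units and a light family of virtual edges, there are pairwise disjoint routes, one joining the ends of each virtual edge, all of whose units are present, have the given colour and are not forbidden.
\end{lemma}

\proof
Run the restricted experiment, using one independent random variable for each station and one for each leg. The variable of a leg is a uniform real number in $[0,1]$, which selects its block once the adjacent stations are known. Each part shares a variable with at most five parts, itself included.

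For each pair of distinct parts, consider the event that they share a unit. Fix a part. It has at most $C$ units, so by (R1) and lightness, the events pairing it with parts that share no variable with it have total probability at most $C(4/\rho)^3\gamma=1/100$. By (R2), the other events involving it have total probability $O(1/q)$. Every event that shares a variable with a given event involves one of at most ten parts. These events have total probability at most $1/10+O(1/q)\leq1/8$, and the Local Lemma completes the proof.
\qed

\begin{lemma}\label{linked}
For every homogeneous group $G$ and every $r$, there are arbitrarily large $m$ such that $X_m$ is fully $r$-linked.
\end{lemma}

\proof
We keep the notation above. Since $m$ is large, $X_m$ is bipartite if and only if $X$ is. The proof has three steps, one for each colour.\\

\noindent{\bf Step 1: a $2$-factor}

By Lemmas \ref{placement}$(3)$ and \ref{routing}, we can replace all the requests by disjoint routes of colour $1$. After borrowing the units of these routes we have a $2$-factor of $X_m$ with one cycle for each coset of $K$. The cycle belonging to a coset contains all the ports in that coset, and the long paths of all its units of colours $2$ and $3$.\\

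\noindent{\bf Step 2: a Hamilton cycle}

In this step implied constants depend only on $C$, $K_0$ and $\rho$. Let $x\in H$ and $t\in\{s_{j+1},\ldots,s_m\}$. Join an end of the port of $xK_0$ to an end of the port of $xtK_0$ by a walk of length less than $2|K_0|$ which uses the edge from $x$ to $xt$ and otherwise stays within one of these two cosets. Lemma \ref{exchange} turns the two ports into two virtual edges $W$ and $W'$ of length $O(1)$. A {\em connector at $(x,t)$} is an outcome of the restricted experiment in colour $2$ for $W$ and $W'$ in which no unit is repeated. By (R2) the outcome is a connector with probability at least $1/2$, and a {\em random connector} is obtained by conditioning on this event.

To apply a connector, delete its two ports, borrow its units and insert its two routes. In any $2$-factor that contains the relevant long paths and has the two ports on different cycles, this merges those two cycles and neither merges nor splits any others.

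Regard each connector at $(x,t)$ as an edge joining $xK$ to $xtK$, and take the graphic matroid of the resulting connected multigraph. Two connectors conflict if they share a port or a unit. To obtain a random base, fix a set of pairs $(x,t)$ forming a spanning tree on the cosets of $K$, translate it by a uniformly random element of $H$, and choose a random connector at each pair. The translate contains $(x,t)$ with a probability $c_t$ that does not depend on $x$, and $\sum_tc_t<1/|K|$.

The expected number of connectors in the base that use a given port is at most $2|K_0|/|K|$. By (R1), the expected number whose units contain a given vertex $v$ is at most
$$2(4/\rho)^3\sum_tc_t\sum_{x\in H}\big(\nu_W(v)+\nu_{W'}(v)\big),$$
where $W$ and $W'$ depend on $(x,t)$. For fixed $t$ there are only $O(1)$ possibilities for the walks $x^{-1}W$ and $x^{-1}W'$. So the inner sum is $O(1)$ by (\ref{nu}), and the whole expression is $O(1/|K|)$. A connector has two ports and $O(1)$ units, and hence conflicts on average with $O(1/|K|)$ elements of the base. As $j$ is large, Lemma \ref{conflictfree} gives a conflict-free spanning tree of connectors. Applying them one at a time produces a Hamilton cycle $Z$ of $X_m$ that contains the long path of every unit of colour $3$.\\

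\noindent{\bf Step 3: prescribed ends}

Let $R$ and $a_1,b_1,\ldots,a_n,b_n$ be as in the definition of a fully $r$-linked graph. Forbid the units of colour $3$ whose long paths meet $R$. There are at most $r$ of these. By a {\em segment} we mean a component of $Z-R$, or a single vertex of $R\setminus\{a_1,b_1,\ldots,a_n,b_n\}$. There are at most $2r$ segments.

We claim that the segments can be ordered and oriented so that, in passing from $a_1$ through all the segments to $b_1$, each jump is between an admissible pair. This is trivial unless $X_m$ is bipartite. In that case the union of the segments has equally many vertices in each part. So the number of segments with both ends in the part containing $b_1$ equals the number with both ends in the part containing $a_1$. We take these alternately, starting with one of the first kind, and then take the remaining segments, entering each in the part containing $b_1$.

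For each jump, and for each pair $a_i,b_i$ with $i\geq2$, take a shortest walk of odd length between the two vertices. Such a walk is the projection of a shortest path in the bipartite double cover of $X_m$, and so only $O(C)$ of its terms are within distance $2C+2$ of any given vertex $v$. These $O(r)$ virtual edges therefore satisfy $\sum_W\nu_W(v)=O(Cr/q)$, and form a light family.

Replace them by the routes of colour $3$ given by Lemma \ref{routing}, and borrow the units used. The long path of each such unit lies within a segment and avoids $R$, so the ends of the segments are not affected. We obtain disjoint paths from $a_i$ to $b_i$ that cover $H$. Every edge of these paths has an end in a borrowed unit or in $Z-R$, so none has both ends in $R$.
\qed

\noindent{\bf Proof of Theorem \ref{mainthm}}\quad
We may assume $k\geq2$. Suppose there are counterexamples $(\Gamma,S)$ with $|\Gamma|$ arbitrarily large. Replacing $S$ by a minimal generating subset only deletes edges, so we may assume that each $S$ is irredundant. The sizes of these sets are unbounded because $|\Gamma|\leq f(|S|)$. Let $G$ be the homogeneous group given by Lemma \ref{limit}, and put $\ell=f(2)$ and $r=4k^2\ell^3$. By Lemma \ref{linked} there is an $m$ such that $|G_m|\geq r$ and $X_m$ is fully $r$-linked.

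Some counterexample has generators $g_1,\ldots,g_{km}$ corresponding to $s_1,\ldots,s_{km}$. Divide them into $k$ sets $J_1,\ldots,J_k$ of size $m$. By homogeneity each $\Cay(\langle J_i\rangle,J_i)$ is isomorphic to $X_m$. Lemma \ref{lifting} now gives $k$ pairwise edge-disjoint Hamilton cycles in this counterexample, which is a contradiction.
\qed

\begin{thebibliography}{99}

\bibitem{AhaBer} R. Aharoni and E. Berger, The intersection of a matroid and a simplicial complex, {\em Trans. Amer. Math. Soc.} {\bf 358} (2006), 4895--4917.

\bibitem{AloSpe} N. Alon and J. H. Spencer, {\em The Probabilistic Method}, 4th edition, Wiley, 2016.

\bibitem{BedDraMuyPav} B. Bedert, N. Dragani\'c, A. M\"uyesser and M. Pavez-Sign\'e, The Lov\'asz conjecture holds for moderately dense Cayley graphs, arXiv:2603.08675.

\bibitem{BraJan} D. Brada\v c and O. Janzer, Hamiltonicity of regular sublinear expanders, arXiv:2605.15043.

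\bibitem{BryHerMaeSmi} D. Bryant, S. Herke, B. Maenhaut and B. R. Smith, Hamilton decompositions of line graphs, arXiv:2012.00988.

\bibitem{Cart} Cartesian products of high dimension are Hamiltonian, preprint, arXiv:2612.28690.

\bibitem{CheQui} C. C. Chen and N. F. Quimpo, On strongly hamiltonian abelian group graphs, in {\em Combinatorial Mathematics VIII}, Lecture Notes in Math. 884, Springer, 1981, 23--34.

\bibitem{ChrHlaMat} D. Christofides, J. Hladk\'y and A. M\'ath\'e, Hamilton cycles in dense vertex-transitive graphs, {\em J. Combin. Theory Ser. B} {\bf 109} (2014), 34--72.

\bibitem{ConEspGirKuhOst} P. Condon, A. Espuny D\'iaz, A. Gir\~ao, D. K\"uhn and D. Osthus, Hamiltonicity of random subgraphs of the hypercube, {\em Mem. Amer. Math. Soc.} {\bf 304} (2024).

\bibitem{ConSloWil} J. H. Conway, N. J. A. Sloane and A. R. Wilks, Gray codes for reflection groups, {\em Graphs Combin.} {\bf 5} (1989), 315--325.

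\bibitem{DraMonMunPokSud} N. Dragani\'c, R. Montgomery, D. Munh\'a Correia, A. Pokrovskiy and B. Sudakov, Hamiltonicity of expanders: optimal bounds and applications, arXiv:2402.06603.

\bibitem{EhrMos} A. Ehrenfeucht and A. Mostowski, Models of axiomatic theories admitting automorphisms, {\em Fund. Math.} {\bf 43} (1956), 50--68.

\bibitem{HalHig} P. Hall and G. Higman, On the $p$-length of $p$-soluble groups and reduction theorems for Burnside's problem, {\em Proc. London Math. Soc.} (3) {\bf 6} (1956), 1--42.

\bibitem{Ham} Y. O. Hamidoune, Quelques probl\`emes de connexit\'e dans les graphes orient\'es, {\em J. Combin. Theory Ser. B} {\bf 30} (1981), 1--10.

\bibitem{Hax} P. E. Haxell, A condition for matchability in hypergraphs, {\em Graphs Combin.} {\bf 11} (1995), 245--248.

\bibitem{KeaWit} K. Keating and D. Witte, On Hamilton cycles in Cayley graphs in groups with cyclic commutator subgroup, {\em Ann. Discrete Math.} {\bf 27} (1985), 89--102.

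\bibitem{KomLis} V. L. Kompel'makher and V. A. Liskovets, Sequential generation of arrangements by means of a basis of transpositions, {\em Kibernetika} {\bf 3} (1975), 17--21.

\bibitem{KuhOst} D. K\"uhn and D. Osthus, On P\'osa's conjecture for random graphs, {\em SIAM J. Discrete Math.} {\bf 26} (2012), 1440--1457.

\bibitem{LehMagMir} F. Lehner, F. Maghsoudi and B. Miraftab, Cayley graphs of order $pqrs$ are Hamiltonian, arXiv:2607.14440.

\bibitem{Lov} L. Lov\'asz, Problem 11, in {\em Combinatorial Structures and their Applications}, Gordon and Breach, 1970.

\bibitem{Mon} R. Montgomery, Spanning trees in random graphs, {\em Adv. Math.} {\bf 356} (2019), 106793.

\bibitem{MutNumWal} T. M\"utze, J. Nummenpalo and B. Walczak, Sparse Kneser graphs are Hamiltonian, {\em J. London Math. Soc.} {\bf 103} (2021), 1253--1275.

\bibitem{PakRad} I. Pak and R. Radoi\v ci\'c, Hamiltonian paths in Cayley graphs, {\em Discrete Math.} {\bf 309} (2009), 5501--5508.

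\bibitem{Rap} E. Rapaport Strasser, Cayley color groups and Hamilton lines, {\em Scripta Math.} {\bf 24} (1959), 51--58.

\bibitem{RodRucSze} V. R\"odl, A. Ruci\'nski and E. Szemer\'edi, A Dirac-type theorem for $3$-uniform hypergraphs, {\em Combin. Probab. Comput.} {\bf 15} (2006), 229--251.

\bibitem{Wit} D. Witte, Cayley digraphs of prime-power order are hamiltonian, {\em J. Combin. Theory Ser. B} {\bf 40} (1986), 107--112.

\bibitem{Zel1} E. I. Zelmanov, Solution of the restricted Burnside problem for groups of odd exponent, {\em Math. USSR-Izv.} {\bf 36} (1991), 41--60.

\bibitem{Zel2} E. I. Zelmanov, A solution of the restricted Burnside problem for $2$-groups, {\em Math. USSR-Sb.} {\bf 72} (1992), 543--565.

\end{thebibliography}

\end{document}
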